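\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\kb}{\bar k}

\begin{document}

\title[The Hasse Principle for Trialitarian Groups]{The Hasse Principle and Zero Cycles of Degree One for Trialitarian Groups}
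\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a perfect field with $\vcd(k)\le 2$. We prove that every simply connected $k$-group of trialitarian type $D_4$ satisfies a Hasse principle with respect to the real closures of $k$. In particular, Serre's Conjecture II holds for all trialitarian groups. It follows that a principal homogeneous space under a connected linear $k$-group with no factor of type $E_6$, $E_7$ or $E_8$ has a rational point as soon as it has a zero cycle of degree one.
\end{abstract}

\maketitle

\section*{Introduction}

This paper concerns a question raised by Serre \cite[\S 2.4]{Serre}.

\begin{description}
\item[Q] Let $G$ be a connected linear algebraic group over a field $k$. Must a principal homogeneous space under $G$ which carries a zero cycle of degree one have a rational point?
\end{description}

Write $\Omega$ for the set of orderings of $k$, and $k_v$ for the real closure at $v\in\Omega$. The group $G$ satisfies a \emph{Hasse principle} over $k$ if $H^1(k,G)\to\prod_{v\in\Omega}H^1(k_v,G)$ is injective. Colliot-Th\'el\`ene conjectured that this holds whenever $G$ is semisimple and simply connected and $k$ is perfect with $\vcd(k)=\cd(k(\sqrt{-1}))\le2$; see \cite{BP98}. When $\Omega$ is empty, this is Serre's Conjecture II.

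Sansuc \cite{Sansuc} answered {\bf Q} positively over number fields. Black \cite{Black} did so over perfect fields with $\vcd(k)\le 2$, on the assumption that $G^{sc}$ satisfies a Hasse principle. Here $G^{sc}$ is the simply connected cover of the derived group of the reductive quotient of $G$. By the work of Bayer-Fluckiger and Parimala \cite{BP95,BP98}, the assumption holds for factors of classical type, of type $F_4$ and of type $G_2$. This leaves trialitarian $D_4$ and the three types $E_n$. We remove the assumption for trialitarian $D_4$.

\begin{theorem}\label{A}
Let $k$ be a perfect field with $\vcd(k)\le2$, let $L_1,\dots,L_m$ be finite extensions of $k$ with $\gcd([L_i:k])=1$, and let $G$ be a connected linear algebraic $k$-group. Suppose that the simple factors of $G^{sc}$ of type $E_6$, $E_7$ or $E_8$ satisfy a Hasse principle over $k$. Then
\[
H^1(k,G)\to\prod_{i=1}^m H^1(L_i,G)
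\]
has trivial kernel. If there are no such factors, this map is injective.
\end{theorem}

We obtain this by proving the conjectures of Colliot-Th\'el\`ene and Serre for all trialitarian groups.

\begin{theorem}\label{B}
Let $k$ be a perfect field with $\vcd(k)\le2$. Every simply connected $k$-group $G$ of type ${}^3D_4$ or ${}^6D_4$ satisfies a Hasse principle over $k$. In particular, $H^1(k,G)=1$ if $\cd(k)\le2$.
\end{theorem}

A trialitarian group becomes a classical group $\Spin(A,\sigma)$ over a cubic extension $K$ of $k$. The algebra $A$, of degree $8$, is called its Allen algebra. Theorem \ref{B} comes from the following descent theorem, which assumes nothing about the prime $2$.

\begin{theorem}\label{C}
Let $k$ be a field of characteristic $0$ with $\cd_3(k)\le2$. Let $G$ be a simply connected trialitarian $k$-group with cubic extension $K$. Then $H^1(k,G)\to H^1(K,G)$ is injective.
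\end{theorem}

Conjecture II was known for trialitarian groups which are quasi-split \cite{KMRT,Garibaldi,Gille01,Chernousov}, and more generally, by work of Gille, when the Allen algebra has index at most $2$ \cite{Gille01,Gille19}. It was also known over special fields, such as $C_2$-fields \cite{Chernousov} and the fields studied in \cite{CGP}. Chernousov \cite{Chernousov} showed that locally trivial torsors under quasi-split trialitarian groups are trivial when $\vcd(k)\le 2$. Theorem \ref{B} places no restriction on the Allen algebra or on the real forms of $G$.

We do not remove the hypothesis on the factors of type $E_n$ from Theorem \ref{A}. Doing so would prove Conjecture II for $E_8$, because $E_8$-torsors have zero cycles of degree one when $\cd(k)\le2$; see \cite{ILA}.

The proof of Theorem \ref{C} uses operations $\psi^n$ on $H^1(k,G)$, for odd $n$, as a substitute for restriction and corestriction. We show that two torsors which agree over $K$ have the same image under $\psi^3$. We then show that $\psi^{513}=\psi^{171}\circ\psi^3$ is the identity when $\cd_3(k)\le2$. For this we let $G$ and a twist of $G$ act on a Lie algebra of type $E_8$, and use its root elements to compare different reductions of a torsor to maximal tori.

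Several ingredients come from elsewhere. Power operations on $H^1$ were introduced over local and global fields by Borovoi and Reichstein \cite{BR}. Those used here are built from regular elements \cite{Steinberg} and the gerbe of regular centralizers \cite{Ngo}. The use of unramified torsors on the affine line follows Gille's proof of his norm principle \cite{Gille97}. The model of $E_8$ is the triality form of the magic square \cite{Elduque,EO}.

\section{Algebraic Groups}

Until the proof of Theorem \ref{B}, the field $k$ has characteristic $0$ and $G$ is a simply connected, absolutely almost simple $k$-group of type $D_4$, not necessarily trialitarian. We write $\fg$ for its Lie algebra, $Z$ for its center and $G^{ad}$ for $G/Z$.

The Galois group of $k$ permutes the three irreducible $8$-dimensional representations $V_1,V_2,V_3$ of $G_{\kb}$. Let $K$ be the corresponding cubic \'etale algebra. We regard its elements as Galois equivariant triples $(\mu_1,\mu_2,\mu_3)\in\kb^3$. The group $G$ is \emph{trialitarian} if $K$ is a field. The center $Z$ is the kernel of the norm $R_{K/k}(\{\pm1\})\to\{\pm1\}$.

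The Weyl group contains $-1$, and the automorphism group of the root system has order $1152=2^7\cdot9$. Hence $H^1(k,T)$ is killed by $1152$ for every maximal torus $T$ of $G$. A class killed by $9$ becomes trivial over an extension of odd degree, namely the fixed field of a Sylow $2$-subgroup of the splitting group of $T$.

Let $\mathfrak l$ be a simple Lie algebra of type $D_4$ or $E_8$, with Killing form $\langle\ ,\ \rangle$. A \emph{root element} of $\mathfrak l$ is a nonzero root vector for some Cartan subalgebra of $\mathfrak l_{\kb}$. Equivalently, it is a nonzero $u$ with $[u,[u,\mathfrak l_{\kb}]]\subset\kb u$. We use the following standard facts.
\begin{itemize}
\item The root elements form a single orbit $O$. It is a cone, of dimension $10$ in type $D_4$ and $58$ in type $E_8$.
\item $\mathbb P(O)$ is a variety of maximal parabolic subgroups, of a type which is its own opposite. Its geometric Picard group is $\mathbb Z$.
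\item If $O(k)\ne\emptyset$, then $O(k)$ is dense, and any two rational points of $\mathbb P(O)$ lie in an open subset isomorphic to an affine space. (Take the big cell of a parabolic $k$-subgroup opposite to both.)
\item If $u,v\in O$ satisfy $\langle u,v\rangle=0$ and $[u,v]\neq0$, then $[u,v]\in O$. (By the Bruhat decomposition, $u$ and $v$ are root vectors for a common Cartan subalgebra.)
\end{itemize}

\begin{lemma}\label{cube}
If $\fg$ has a root element over $k$, then $G$ is quasi-split over an extension of degree at most $2$.
\end{lemma}

\begin{proof}
The line through the root element is stabilized by a parabolic $k$-subgroup whose Levi subgroup $L$ has type $3A_1$. The representation of $L$ on the abelianized unipotent radical is a $k$-form of $\kb^2\otimes\kb^2\otimes\kb^2$. A general vector of this space is a sum of two decomposable tensors, uniquely up to order. Choose such a vector rational over $k$. Each summand is defined over an extension of degree at most $2$, and the stabilizer of its line is a Borel subgroup of $L$.
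\end{proof}

An element of $\fg$, $G$ or $G^{ad}$ is \emph{regular} if its centralizer has dimension $4$. In each case the nonregular elements form a closed subset of codimension $3$.

Let $\kappa\supset\kb$ be algebraically closed. Call $\gamma\in G^{ad}(\kappa((t)))$ \emph{admissible} if $\Ad(\gamma)$ fixes an element of $\fg\otimes\kappa[[t]]$ whose reduction modulo $t$ is regular. This property is preserved by inversion and by conjugation under $G^{ad}(\kappa[[t]])$.

\begin{lemma}\label{adm}
Let $h\in G^{ad}(\kappa[[t]])$.
\begin{enumerate}
\item There is a closed subset of $G^{ad}_{\kb}$ of codimension at least $2$ such that $h$ is admissible whenever its reduction lies outside that subset.
\item For each cocharacter $\lambda$ of $G^{ad}_{\kb}$, there is a dense open subset of $G^{ad}_{\kb}$ such that $\lambda(t)h$ is admissible whenever the reduction of $h$ lies in that subset.
\end{enumerate}
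\end{lemma}

\begin{proof}
(1) Let $su$ be the Jordan decomposition of the reduction. Outside a closed subset of codimension at least $2$, the element $su$ is regular and the centralizer $\mathfrak m$ of $s$ in $\fg_\kappa$ has semisimple rank at most $1$. Then $\mathfrak m$ is a Levi subalgebra. The sum of $\log u$ and a general central element of $\mathfrak m$ is regular and is fixed by $su$. The fixed module of $\Ad(h)$ is saturated and has rank at least $4$, so it surjects onto the $4$-dimensional fixed space of $su$.

(2) Put $a=\lambda(t)$. Let $L$ be the centralizer of $\lambda$, and let $U$, $U^-$ be the unipotent subgroups on which $\lambda$ has positive, respectively negative, weights. The formula
\[
\varphi(u,m,v)=u\,(a^{-1}va)\,m\,v^{-1}(aua^{-1})^{-1}
\]
defines a morphism $U\times L\times U^-\to G^{ad}$ over $\kappa[[t]]$. Its reduction is the open immersion $(u,m,v)\mapsto umv^{-1}$. Suppose the reduction of $h$ lies in the image, with $L$-component regular semisimple in $L$. By Hensel's lemma, $h=\varphi(u,m,v)$ for some points $u,m,v$ over $\kappa[[t]]$. With $g=(aua^{-1})v$ we get $ah=g(am)g^{-1}$.

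By Hensel's lemma again, $m$ is conjugate under $L(\kappa[[t]])$ to a point of a maximal torus $S$ of $L$. Thus $ah$ is conjugate under $G^{ad}(\kappa[[t]])$ to a point of $S$ over $\kappa((t))$. Such a point fixes $\Lie S$, so it is admissible.
\end{proof}

\section{Galois Cohomology and Regular Elements}

We use the word torsor for principal homogeneous space, and write $1$ for the trivial class. For a right $G$-torsor $P$, put $G_P=\Aut_G(P)$ and $\fg_P=P\times^G\fg$. Twisting gives a bijection $H^1(k,G_P)\to H^1(k,G)$ which sends $1$ to $P$. We need three known results.

\begin{enumerate}
\item[(N)] Two $G$-torsors over a complete discrete valuation ring containing $k$ are isomorphic if they are isomorphic over its fraction field \cite{Nisnevich}. By induction on a regular system of parameters, two generically isomorphic $G$-torsors over a regular local $k$-algebra therefore have isomorphic closed fibers.
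\item[(RR)] Every $G$-torsor over $\mathbb A^1_k$ comes from $k$ \cite{RR}.
\item[(R)] If $G$ is quasi-split, the Rost invariant $H^1(k,G)\to H^3(k,\mathbb Q/\mathbb Z(2))$ has trivial kernel, and its values are killed by $6$ \cite{Garibaldi,Chernousov,GMS}. (When $G$ is not trialitarian, the first assertion follows from the Arason--Pfister Hauptsatz.)
\end{enumerate}

\begin{lemma}\label{constant}
Let $P$ be a $G$-torsor over $F=k(\mathbb A^n)$ which extends to the local ring of every point of codimension one of $\mathbb A^n$. Then $P$ comes from a torsor $P_0$ over $k$. If $P$ extends to the local ring of a rational point on a smooth variety with function field $F$, then the fiber at that point is $P_0$.
\end{lemma}

\begin{proof}
Put $F'=k(\mathbb A^{n-1})$. By gluing, $P$ extends to $\mathbb A^1_{F'}$, so by (RR) it comes from a torsor $P'$ over $F'$. Let $y$ be a point of codimension one of $\mathbb A^{n-1}$. Then $P$ extends to an open neighborhood of the generic point of $y\times\mathbb A^1$, and this neighborhood contains $(y,b)$ for some $b\in k$. Restriction to $\mathbb A^{n-1}\times b$ gives a torsor over the local ring of $y$, whose generic fiber is $P'$ by (N). The first assertion follows by induction on $n$. The second follows from (N).
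\end{proof}

Let $\fc=\Spec k[\fg]^G$. For each torsor $P$ there is a canonical map $\chi:\fg_P\to\fc$, and $\chi(-X)=\chi(X)$. Let $S$ be a $k$-scheme and $a\in\fc(S)$. Denote by $\cG_a$ the stack over $S$ of pairs $x=(P,X)$, where $P$ is a $G$-torsor and $X$ is a section of $\fg_P$, regular in every fiber, with $\chi(X)=a$. We call $P$ the \emph{underlying torsor} of $x$.

There is a smooth commutative affine group scheme $J$ over $\fc$ such that $\cG_a$ is a gerbe banded by $J_a=a^*J$. This is proved in \cite[\S\S2.1--2.2]{Ngo} and passes to forms of $G$ by descent. Explicitly, objects exist \'etale locally, any two are locally isomorphic, and there are identifications $\Aut(x)=J_a$ compatible with all isomorphisms. So $\Isom(x,y)$ is a $J_a$-torsor, and for each $J_a$-torsor $\theta$ there is a twist $x+\theta$ with $\Isom(x,x+\theta)=\theta$. We write the product of $J_a$-torsors additively.

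If $X\in\fg_P(k)$ is regular semisimple with centralizer $T$, then $J_a=T$. In that case the underlying torsor of $x+\theta$ is the image of $\theta$ under $H^1(k,T)\to H^1(k,G_P)\to H^1(k,G)$.

For $x=(P,X)$ put $x^-=(P,-X)$. The functor $x\mapsto x^-$ acts on the band by inversion. This holds over the regular semisimple locus of $\fc$ because $-1$ lies in the Weyl group, and then everywhere by density. Define
\[
\xi(x)=\Isom(x^-,x),\qquad x^{(n)}=x+\tfrac{n-1}{2}\,\xi(x)\quad(n\text{ odd}).
\]
Since $(x+\theta)^-\cong x^--\theta$, we have $\xi(x+\theta)\cong\xi(x)+2\theta$. Consequently
\begin{equation}\label{power}
(x+\theta)^{(n)}\cong x^{(n)}+n\theta,\qquad \xi(x^{(n)})\cong n\,\xi(x),\qquad (x^{(n)})^{(n')}\cong x^{(nn')}.
\end{equation}

\begin{lemma}\label{psi}
Let $P$ be a $G$-torsor over $k$ and let $n$ be odd. The class $\psi^n(P)\in H^1(k,G)$ of the underlying torsor of $(P,X)^{(n)}$ does not depend on the regular element $X\in\fg_P(k)$. Moreover, $\psi^{n'}\circ\psi^n=\psi^{nn'}$.
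\end{lemma}

\begin{proof}
Apply the construction to the tautological object over the regular locus of $\fg_P$. This gives a $G$-torsor on the complement of a subset of codimension $3$ in an affine space. By Lemma \ref{constant}, its fibers at rational points are all isomorphic. The last assertion follows from \eqref{power}.
\end{proof}

\section{The Cubic Extension}

In this section $G$ is trialitarian. No assumption is made on cohomological dimension.

\begin{lemma}\label{average}
Let $S$ be a $k$-scheme and $a\in\fc(S)$. To each object $x$ of $\cG_a$ over $S_K$ one can attach an object $\Av(x)$ over $S$, in such a way that $\Av(y_K)\cong y^{(3)}$ for every object $y$ over $S$. The construction commutes with base change, and with equivalences $\cG_a\to\cG_{a'}$ which commute with $x\mapsto x^-$.
\end{lemma}

\begin{proof}
\'Etale locally on $S$, choose an object $y$ and form
\[
y+\xi(y)+N_{K/k}\Isom(y_K,x),
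\]
where $N_{K/k}$ denotes the norm of $J_a$-torsors. An automorphism $j$ of $y$ acts on the three terms by $j$, $j^2$ and $j^{-3}$, so it acts trivially on their sum. The sum is therefore independent of $y$ up to a canonical isomorphism, and it descends to $S$. The stated properties are clear from the formula.
\end{proof}

\begin{lemma}\label{cubic}
If a $G$-torsor $P$ over $k$ is trivial over $K$, then $\psi^3(P)=\psi^3(1)$.
\end{lemma}

\begin{proof}
We construct a constant family of torsors, depending only on $G$, which has $\psi^3(P)$ as a fiber for every such $P$.

\emph{Step 1: the parameter space.} Write $K\otimes K=K\times M$. The geometric points of $M$ are the ordered pairs $(i,j)$ with $i\ne j$, and we view $M$ as a $K$-algebra through the first index. Write $G_K=\Spin(A,\sigma)$ and put $\cV=R_{M/k}(\SO(A,\sigma)_M)$. A geometric point of $\cV$ is a family $z=(z_{ij})_{i\neq j}$ with $z_{ij}\in\SO(V_i)$. We use the same notation for the images of the $z_{ij}$ in $G^{ad}$.

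Let $\mathbb A$ be the Weil restriction to $k$ of the space of skew elements of $A\otimes_K M$. The Cayley transform $z_{ij}=(1+s_{ij})(1-s_{ij})^{-1}$ identifies the open subset of $\mathbb A$ on which all $\det(1-s_{ij})$ are nonzero with an open subset of $\cV$. Put $F=k(\mathbb A)=k(\cV)$.

\emph{Step 2: the family.} For a $k$-algebra $R$ and $z\in\cV(R)$, let $\fj_z$ be the $R$-module of pairs $(X,Y)$ of elements of $\fg\otimes K\otimes R$ whose components over $\kb$ satisfy
\begin{equation}\label{hexagon}
X_i=\Ad(z_{ij})Y_j\qquad(i\ne j).
\end{equation}
These six equations are the edges of a hexagon with vertices $X_1,Y_2,X_3,Y_1,X_2,Y_3$. After extending scalars to $\kb$, the map $(X,Y)\mapsto X_1$ thus identifies $\fj_z$ with the fixed module of
\[
\gamma(z)=z_{12}z_{32}^{-1}z_{31}z_{21}^{-1}z_{23}z_{13}^{-1}\in G^{ad}.
\]
By \eqref{hexagon} the three points $\chi(X_i)$ agree, so $a=\chi(X)$ lies in $\fc(R)$. If $X$ is regular in every fiber, then $(G,X)$ is an object of $\cG_a$ over $R\otimes K$, and $\Av(G,X)$ is an object over $R$.

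Take for $z$ the generic point of $\cV$. Then $\gamma(z)$ is regular semisimple, so there is $(X,Y)\in\fj_z$ with $X$ regular semisimple. Let $\Phi$ be the underlying torsor of $\Av(G,X)$, a $G$-torsor over $F$.

The class of $\Phi$ does not depend on $(X,Y)$. Indeed, let $(X',Y')$ be another choice, with $a'=\chi(X')$. Then $X'$ centralizes $X$, so it defines an element of $\Lie(J_a)\otimes K$. By \eqref{hexagon} the three components of this element agree, so it lies in $\Lie(J_a)$. For any object $(Q,W)$ of $\cG_a$ it therefore defines a section $W'$ of $\fg_Q$. The functor $(Q,W)\mapsto(Q,W')$ is an equivalence $\cG_a\to\cG_{a'}$. It commutes with $x\mapsto x^-$, preserves underlying torsors, and sends $(G,X)$ to $(G,X')$. So Lemma \ref{average} applies.

\emph{Step 3: $\Phi$ is constant.} Let $R$ be the local ring of a point of codimension one of $\mathbb A$, and let $z$ still be the generic point. To extend $\Phi$ to $R$, it suffices to find $(X,Y)\in\fj_z$ such that $X$ is integral and has regular reduction. The pairs with $X$ integral form an $R$-lattice in $\fj_z$, and regularity is a Zariski open condition on the reduction of this lattice. Since the residue field is infinite, we may look for $(X,Y)$ over the completed strict henselization $\kappa[[t]]$ of $R$.

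At most one of the functions $\det(1-s_{ij})$ vanishes at the closed point, since they involve disjoint sets of variables. So at least five of the $z_{ij}$ are integral. A hexagon with one edge removed is still connected. Hence, if $X_1$ is integral with regular reduction, so are $X_2$ and $X_3$. It remains to show that $\gamma(z)$ is admissible.

Suppose that no determinant vanishes. The morphism $\gamma:\cV_{\kb}\to G^{ad}_{\kb}$ is flat, so the reduction of $\gamma(z)$ lies over a point of codimension at most one. Lemma \ref{adm}(1) applies.

Suppose that $\det(1-s_{ij})$ vanishes. Our divisor is then pulled back from a divisor in the $(i,j)$ factor of $\mathbb A_{\kb}$. Let $\kappa_0[[t]]\subset\kappa[[t]]$ be the completed strict henselization of that factor along that divisor. The Cartan decomposition gives $z_{ij}=g_1\lambda(t)g_2$ with $g_1,g_2\in G^{ad}(\kappa_0[[t]])$. One of $\gamma(z)^{\pm1}$ is conjugate, by an integral element, to $z_{ij}h$, where $h$ is a product of the other five components or their inverses. This is in turn conjugate, by $g_1$, to $\lambda(t)g_2hg_1$. The reduction of $h$, and hence that of $g_2hg_1$, is a generic point of $G^{ad}$ over $\kappa_0$. Lemma \ref{adm}(2) applies.

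By Lemma \ref{constant}, $\Phi$ comes from a torsor $\Phi_0$ over $k$.

\emph{Step 4: specialization.} Choose $p=(p_1,p_2,p_3)\in P(K)$ and a regular semisimple $W\in\fg_P(k)$, with centralizer $T\subset G_P$. Define $X\in\fg\otimes K$ by $W=[p_i,X_i]$. For $y=(y_{ij})\in T(M)$, define $(z_{ij})\in G(M)$ by $y_{ij}p_j=p_iz_{ij}$, and let $z$ be its image in $\cV(k)$. Then $(X,X)\in\fj_z$.

Under the trivialization $p_1$, the element $\gamma(z)$ is the image of $y_{12}y_{32}^{-1}y_{31}y_{21}^{-1}y_{23}y_{13}^{-1}\in T(\kb)$. As $T(M)$ is dense in $R_{M/k}T_M$, we can choose $y$ so that $\gamma(z)$ is regular semisimple. The modules $\fj$ then form a vector bundle of rank $4$ near $z$, and $(X,X)$ extends to a local section. This section extends $\Phi$ to the local ring of $z$. The fiber at $z$ is the underlying torsor of
\[
\Av(G,X)\cong\Av((P,W)_K)\cong(P,W)^{(3)}.
\]
By Lemma \ref{constant}, $\psi^3(P)=\Phi_0$. The same argument applies to the trivial torsor.
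\end{proof}

\section{Root Elements in Type $E_8$}

Let $G$ again be any simply connected group of type $D_4$. When $G$ is split, $G\times G$ acts on the split Lie algebra $\fe$ of type $E_8$, and
\[
\fe=\fg\oplus\fg\oplus\bigoplus_{i=1}^3V_i\otimes V_i .
\]
This decomposition is orthogonal for the Killing form; see \cite{Elduque}. The roots are $(\alpha,0)$ and $(0,\alpha)$ for roots $\alpha$ of $G$, and $(w,w')$ for weights $w,w'$ of the same $V_i$.

Let $N\subset\Aut(\fe)$ be the group of elements which preserve each copy of $\fg$ and induce the same automorphism on both. Any automorphism of the root system $D_4$, applied to both coordinates, preserves the roots of $\fe$. So there is an exact sequence
\[
1\to Z\to N\to\Aut(G)\to1,
\]
where $Z$ acts through the second factor of $G\times G$.

The diagonal copy of $G$ fixes one line $\fs_i$ in each $V_i\otimes V_i$. Its fixed algebra is $\fs=\fs_1\oplus\fs_2\oplus\fs_3$.

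\begin{lemma}\label{sl2}
The algebra $\fs$ is of type $A_1$, and its nonzero isotropic vectors are root elements of $\fe$.
\end{lemma}

\begin{proof}
Work over $\kb$. The subalgebra $\fg\oplus\fg\oplus (V_1\otimes V_1)$ is $\mathfrak{so}(V_1\oplus V_1)$, and its complement is a half-spin representation. The space $V_1\oplus V_1$ is the sum of two totally isotropic subspaces stable under the diagonal, each isomorphic to $V_1$. Accordingly, the half-spin representation is $\bigwedge^{even}V_1$ or $\bigwedge^{odd}V_1$. The second has no $G$-invariants, so it is the first. The lines $\bigwedge^0V_1$ and $\bigwedge^8V_1$ are opposite root spaces of $\fe$ contained in $\fs$. They generate $\fs$, since $\dim\fs=3$.
\end{proof}

Let $C\subset\mathbb P(\fs)$ be the conic of isotropic lines. Sending $e=e_1+e_2+e_3$ to $(\langle e_i,e_i\rangle)_i$ defines an $N$-equivariant map from $C$ to the line $\mu_1+\mu_2+\mu_3=0$ in $\mathbb P^2$. The group $Z$ acts on the $\fs_i$ by its three nontrivial characters. Hence it acts simply transitively on each fiber over the locus $\mu_1\mu_2\mu_3\ne0$.

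Now let $G$ be the twist of the split group by a cocycle $(c_\sigma)$, and fix $\mu\in K^\times$ with $\Tr_{K/k}\mu=0$. Choose $[e]\in C(\kb)$ over $[\mu]$. Each $c_\sigma$ has a unique lift $n_\sigma\in N(\kb)$ with $n_\sigma\sigma[e]=[e]$, and by uniqueness $(n_\sigma)$ is a cocycle. Twisting by it gives a $k$-form $\fe_\mu$ of $\fe$ with an action of $G\times G$. After scaling, $e$ is a root element of $\fe_\mu$ which is rational over $k$ and fixed by the diagonal.

Write $ge$ for $(1,g)e$, and let $\tau_i$ be the character of $V_i$. The vector $e_i$ is a multiple of the identity of $V_i\otimes V_i=\operatorname{End}(V_i)$, and the Killing form on this summand is a multiple of the product form. Hence
\begin{equation}\label{coefficient}
\langle e,ge\rangle=c\sum_{i=1}^3\mu_i\tau_i(g)\qquad(g\in G)
\end{equation}
for a constant $c\neq0$.

For a $G$-torsor $P$ over $k$, put $\fe_{\mu,P}=P\times^G\fe_\mu$, where $G$ acts through the second factor. This algebra contains $\fg\oplus\fg_P$ and carries an action of $G\times G_P$.

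A \emph{toral reduction} of $P$ is a pair $(T,\theta)$, where $T$ is a maximal $k$-torus of $G$ and $\theta\subset P$ is a $T$-torsor over $k$. It embeds $T$ in $G_P$, and so diagonally in $G\times G_P$. Let $\fd_\theta$ be the derived algebra of the subalgebra of $\fe_{\mu,P}$ fixed by this diagonal torus. Over $\kb$ it is spanned by
\[
\mathfrak t^-=\{(X,-X):X\in\Lie T\}
\]
and the root spaces of the $24$ roots $(w,-w)$. It has type $D_4$, and its root elements are the root elements of $\fe_{\mu,P}$ which it contains. We call $(T,\theta)$ \emph{$\mu$-good} if $\fd_\theta$ has a root element over $k$.

\begin{lemma}\label{compare}
Let $(T_1,\theta_1)$ and $(T_2,\theta_2)$ be $\mu$-good toral reductions of the same torsor $P$. For every integer $n$, the classes $n\theta_1$ and $n\theta_2$ have the same image in $H^1(k,G)$.
\end{lemma}

\begin{proof}
Let $O$ be the variety of root elements of $\fe_{\mu,P}$. Write the projection of $u\in O$ to $\fg\oplus\fg_P$ as $(X(u),-X'(u))$. For $\nu=1,2$ and $u\in O\cap\fd_{\theta_\nu}$, we have $X(u)=X'(u)\in\Lie T_\nu$. The variety $O\cap\fd_{\theta_\nu}$ is geometrically irreducible and spans $\fd_{\theta_\nu}$. So its open subset $O_\nu$ on which $X(u)$ is regular is nonempty. By hypothesis and density, there is a point $u_\nu\in O_\nu(k)$.

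We first show that $\chi(X(u))=\chi(X'(u))$ on $O$. The map
\[
(G\times G_P)\times^{T_1\times T_1}O_1\to O
\]
has finite fibers, because the image of $(g,u)$ determines the torus $g(T_1\times T_1)g^{-1}$. Its source has dimension $48+10=58$, so it is dominant. The identity holds on its image, and hence on $O$.

Next we show that $X(u)$ and $X'(u)$ are regular outside a subset of codimension at least $2$. We may work over $\kb$ and identify $\fe_{\mu,P}$ with $\fe$. The map $X:O\to\fg$ is smooth at every point $u$ lying over the conic $C$. Indeed, if $Y\in\fg\oplus0$ is orthogonal to the tangent space $[\fe,u]$, then $[Y,u]=0$. As some component of $u$ in $\fs$ is nonzero, $Y$ kills some $V_i$, and so $Y=0$. Thus the cone on which $X$ is not regular has codimension at least $3$ near the points over $C$. This cone cannot contain a divisor, since every divisor of $\mathbb P(O)$ is ample and so meets $C$. The same argument applies to $X'$.

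On the open set where both elements are regular, $x=(G,X(u))$ and $x'=(P,X'(u))$ are objects of the same gerbe. Let $Q$ be the underlying torsor of $x+n\Isom(x,x')$. At $u_\nu$ we have $\Isom(x,x')=\theta_\nu$, so the fiber of $Q$ there is the image of $n\theta_\nu$.

Choose an open affine space in $\mathbb P(O)$ containing $[u_1]$ and $[u_2]$, and a section of $O\to\mathbb P(O)$ over it. After rescaling $u_1$ and $u_2$, the section passes through both. Lemma \ref{constant}, applied to the pullback of $Q$, shows that the two fibers are isomorphic.
\end{proof}

\begin{lemma}\label{quadratic}
Suppose that $P$ is trivial over a quadratic extension $\Delta=k(\sqrt\delta)$. Then, for some $\mu\in K^\times$ of trace zero, $P$ has a $\mu$-good toral reduction $(T,\theta)$ with $2\theta=0$.
\end{lemma}

\begin{proof}
Denote the conjugation of $\Delta/k$ by a bar. For $p\in P(\Delta)$ write $\bar p=pz$. Then $z\in G(\Delta)$ and $\bar z=z^{-1}$. The pairs $(p,\bar p)$ are dense in $(P\times P)_{\kb}$, because $R_{\Delta/k}P_\Delta$ is unirational. So we may assume that $z$ is regular semisimple and that $\tau_1(z),\tau_2(z),\tau_3(z)$ are distinct. The centralizer $T$ of $z$ is defined over $k$, and so is the $T$-torsor $\theta=pT$. Since $\theta$ is trivial over $\Delta$, we have $2\theta=0$.

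The $V_i$ are self-dual and $\bar z=z^{-1}$, so $\tau=(\tau_i(z))_i$ lies in $K$. Choose a nonzero $\mu\in K$ with
\[
\Tr_{K/k}(\mu)=\Tr_{K/k}(\mu\tau)=0 .
\]
Since the $\tau_i(z)$ are distinct, no $\mu_i$ vanishes. Let $e\in\fe_\mu$ be as above, and put $u=[p,e]\in\fe_{\mu,P}\otimes\Delta$. Both $u$ and $\bar u=[p,ze]$ are root elements of $\fd_\theta\otimes\Delta$. By \eqref{coefficient} and the choice of $\mu$, we have $\langle u,\bar u\rangle=0$.

For $Y\in0\oplus\fg$, the number $\langle Y,[ze,e]\rangle=\langle[Y,ze],e\rangle$ is the derivative of the function \eqref{coefficient} at $z$ in the direction $Y$. The fundamental characters of $G$ have linearly independent differentials at a regular element \cite{Steinberg}, so this derivative is nonzero for some $Y$. Therefore $[u,\bar u]\ne0$. It follows that $\sqrt\delta\,[u,\bar u]$ is a root element of $\fd_\theta$, and it is rational over $k$.
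\end{proof}

\section{Main Result}

The hypothesis on $\cd_3$ enters through the next three lemmas. Recall that it passes to algebraic extensions.

\begin{lemma}\label{small}
Suppose that $\cd_3(k)\le2$ and that $G$ is quasi-split over an extension $\Delta$ of degree at most $2$. Let $T$ be a maximal torus of $G$, and let $\theta\in H^1(k,T)$ satisfy $9\theta=0$. Then the image $P$ of $\theta$ in $H^1(k,G)$ is trivial.
\end{lemma}

\begin{proof}
Since $9$ divides $513$, the first formula of \eqref{power} gives $\psi^{513}(P)=\psi^{513}(1)$.

The torsor $P_\Delta$ is split by an extension of odd degree, so its Rost invariant is killed by $3$. The invariant therefore vanishes, and $P_\Delta$ is trivial by (R). Hence $G_P$ is quasi-split over $\Delta$.

It follows that $G_P$ has a maximal $k$-torus $T'$ which lies in a Borel subgroup over $\Delta$: if $\Delta\ne k$, intersect a general Borel $\Delta$-subgroup with its conjugate. The torus $T'_\Delta$ is quasitrivial, so $H^1(k,T')$ is killed by $2$. For $x=(P,X)$ with $X\in\Lie T'$ regular, we get $x^{(513)}=x+256\,\xi(x)\cong x$. Thus $\psi^{513}(P)=P$. For the same reason $\psi^{513}(1)=1$, and so $P=1$.
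\end{proof}

\begin{lemma}\label{closed}
If $k$ is quadratically closed and $\cd_3(k)\le2$, then $G$ is quasi-split.
\end{lemma}

\begin{proof}
We use the fact that $H^2(-,\mathbb Z/2)$ and $H^3(-,\mathbb Z/2)$ of a field are generated by symbols \cite{Voevodsky}. Let $K'$ be a field factor of $K$, and let $b,c\in K'^{\times}$. The elements $1,-b,-c,bc$ are linearly dependent over $k$, and all elements of $k$ are squares. So the norm form of the quaternion algebra $(b,c)$ is isotropic. Therefore $H^2(K,\mathbb Z/2)=0$. Since $Z$ is a direct factor of $R_{K/k}(\{\pm1\})$, we get $H^2(k,Z)=0$.

Consequently $G$ is the twist of a simply connected quasi-split group $G_0$ by a $G_0$-torsor. The group $H^3(k,\mathbb Q/\mathbb Z(2))$ has no $2$-torsion and no $3$-torsion. So this torsor is trivial by (R).
\end{proof}

\begin{lemma}\label{three}
Suppose that $\cd_3(k)\le2$. For every maximal torus $T$ of $G$ and every $\theta\in H^1(k,T)$ with $9\theta=0$, the image $P$ of $\theta$ in $H^1(k,G)$ is trivial.
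\end{lemma}

\begin{proof}
By Lemmas \ref{closed} and \ref{small}, $P$ is trivial over the quadratic closure of $k$, and hence over a finite tower of quadratic extensions. By induction on the length of the tower, we may assume that $P$ is trivial over a quadratic extension of $k$. Lemma \ref{quadratic} then gives $\mu$ and a $\mu$-good toral reduction $(T_1,\theta_1)$ of $P$ with $2\theta_1=0$.

We claim that $(T,\theta)$ is $\mu$-good as well. Let $\fd_0\subset\fe_\mu$ be the algebra attached to the trivial $T$-torsor. Let $D$ be the simply connected group with Lie algebra $\fd_0$, and let $S$ be its maximal torus with Lie algebra $\mathfrak t^-$. The algebra $\fd_0$ contains $e$. So by Lemma \ref{cube}, $D$ is quasi-split over an extension of degree at most $2$.

The torus $1\times T$ acts on $\fd_0$ and fixes $\mathfrak t^-$ pointwise. It therefore acts through the image $S^{ad}$ of $S$ in $D^{ad}$, and $\fd_\theta$ is the twist of $\fd_0$ by the image of $\theta$ in $H^1(k,S^{ad})$. The isogeny $S\to S^{ad}$ has degree $4$, so it induces a bijection on the $3$-primary parts of $H^1$. Thus the image of $\theta$ lifts to a class in $H^1(k,S)$ killed by $9$. By Lemma \ref{small}, applied to $D$, this class is trivial in $H^1(k,D)$. Hence $\fd_\theta\cong\fd_0$, which proves the claim.

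By Lemma \ref{compare}, the classes $9\theta_1=\theta_1$ and $9\theta=0$ have the same image in $H^1(k,G)$. The first image is $P$ and the second is trivial.
\end{proof}

We can now prove the theorems of the introduction.

\begin{proof}[Proof of Theorem \ref{C}]
Let $P$ be any $G$-torsor, and let $x=(P,X)$ with $X\in\fg_P(k)$ regular semisimple. Then $x^{(513)}=x+256\,\xi(x)$. The class $256\,\xi(x)$ is killed by $9$, since $1152$ divides $9\cdot256$. Lemma \ref{three}, applied to $G_P$, gives $\psi^{513}(P)=P$.

Suppose now that $P_K$ is trivial. By Lemmas \ref{psi} and \ref{cubic},
\[
P=\psi^{513}(P)=\psi^{171}(\psi^3(P))=\psi^{171}(\psi^3(1))=\psi^{513}(1)=1 .
\]
So the restriction map has trivial kernel. This applies to every twist $G_P$ of $G$, and therefore the map is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Suppose first that $k$ has characteristic $0$. Then $\cd_3(k)=\cd_3(k(\sqrt{-1}))\le2$. By twisting, it suffices to show that a torsor $P$ which is trivial over every $k_v$ is trivial.

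Every real closure of $K$ is a real closure of $k$, so $P_K$ is trivial over all of them. The group $G_K$ is simply connected of classical type, and $\vcd(K)\le2$. By the theorem of Bayer-Fluckiger and Parimala \cite{BP95,BP98}, $P_K$ is trivial. By Theorem \ref{C}, $P$ is trivial.

If $k$ has positive characteristic, then $\Omega$ is empty and $\cd(k)=\vcd(k)\le2$. Izquierdo and Lucchini Arteche \cite{ILA} proved that Conjecture II for groups of a given type holds over all fields once it holds over countable fields of characteristic $0$. In type $D_4$, the characteristic $0$ statement follows from the case just treated, the classical case and Shapiro's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Each simple factor of $G^{sc}$ has the form $R_{F/k}H$, where $F/k$ is finite and $H$ is simply connected and absolutely almost simple. By Shapiro's lemma, this factor satisfies a Hasse principle over $k$ if and only if $H$ does over $F$. That is so by \cite{BP95,BP98} for the classical types, $F_4$ and $G_2$, by Theorem \ref{B} for trialitarian $D_4$, and by hypothesis for the remaining types. Thus $G^{sc}$ satisfies a Hasse principle over $k$. Black's theorem \cite{Black}, recalled in the introduction, now shows that the kernel is trivial.

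If $G^{sc}$ has no factor of type $E_6$, $E_7$ or $E_8$, the same holds for every twist of $G$ by a $G$-torsor. The kernel is then trivial for all these twists, so the map is injective.
\end{proof}

Theorem \ref{C} also answers {\bf Q} for trialitarian groups over fields of arbitrary $2$-cohomological dimension.

\begin{corollary}
Let $k$ be a field of characteristic $0$ with $\cd_3(k)\le2$, and let $G$ be a simply connected trialitarian $k$-group. Every principal homogeneous space under $G$ with a zero cycle of degree one has a rational point.
\end{corollary}

\begin{proof}
For simply connected groups of classical type, {\bf Q} has a positive answer over any field of characteristic different from $2$ \cite{Black2}. So the space has a point over $K$, and Theorem \ref{C} applies.
\end{proof}

\end{document}
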